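\documentclass[12pt,a4paper]{article}

\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{times}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\text{\rm id}}
\DeclareMathOperator{\dv}{div}
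\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newenvironment{altproof}[1]
{\noindent{\em Proof of {#1}}.}
{\nopagebreak\mbox{}\hfill $\Box$\par\addvspace{0.5cm}}

\begin{document}

\title{Superlinear equations in an infinite well potential:\\
infinitely many solutions without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the stationary nonlinear Schr\"odinger equation
\[
-\De u+\la a(x)u=f(u),\quad u\in H^1(\R^N),
\]
with a potential well of depth $\la$ and bottom $\Om$, and its infinite well
limit
\[
-\De u=f(u),\quad u\in H^1_0(\Om).
\]
It is an old question whether the second problem has infinitely many solutions
when $f$ is superlinear and subcritical but not odd. We prove that it does, on
every smooth bounded domain in dimension $N\ge3$, when $f$ has different power
growth at $+\infty$ and at $-\infty$. The model is
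$f(u)=u_+^{p-1}-u_-^{q-1}$ with arbitrary exponents $p\ne q$ in $(2,2^*)$.
For every large $k$ we find a solution with exactly $k+1$ nodal domains. The
construction persists in deep finite wells, so the number of solutions of the
first problem tends to infinity with $\la$.
\end{abstract}

{\bf Keywords}: superlinear Dirichlet problem, non-odd nonlinearity, infinitely
many solutions, nodal domains, deep potential well, singular limit, variational
methods\\

{\bf AMS subject classification}: 35J20, 35J25, 35J61, 35B25, 58E05

\section{Introduction}\label{sec:intro}

Let $a:\R^N\to[0,\infty)$ vanish on a bounded domain $\Om$ and be positive
outside. As $\la\to\infty$ the potential $\la a$ becomes an infinite well, and
the stationary nonlinear Schr\"odinger equation
\begin{equation}\label{eq:finite}
-\De u+\la a(x)u=f(u),\quad u\in H^1(\R^N),\tag{$S_\la$}
\end{equation}
turns into the Dirichlet problem
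\begin{equation}\label{eq:infinite}
-\De u=f(u),\quad u\in H^1_0(\Om).\tag{$S_\infty$}
\end{equation}
If $f$ is superlinear, subcritical and odd, then \eqref{eq:infinite} has
infinitely many solutions \cite{AR}, and the number of solutions of
\eqref{eq:finite} tends to infinity with $\la$; see \cite{BW,BPW}. Bartsch and
Parnet \cite{BP} showed that the passage between the two problems needs no
symmetry: every isolated solution of \eqref{eq:infinite} with nontrivial
critical groups continues to deep finite wells. What is missing for general $f$
is a supply of solutions to continue. Whether \eqref{eq:infinite} has infinitely
many solutions without oddness is one of the basic open problems of critical
point theory.\\

We answer this question for nonlinearities whose growth exponents at $+\infty$
and $-\infty$ differ. The equation contains no small parameter and is not close
to an odd one. The singular limit which we exploit is the size of the solution.
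Our solutions are close to a large negative constant in most of $\Om$, and they
have a large number of narrow positive spikes. The spikes behave like point
charges in a neutralizing background, and we place them by maximizing the
energy.\\

The main obstacle is that the background is very unstable. The Morse index of
the linearization at a large negative constant tends to infinity, so the
background cannot be eliminated by minimization. We therefore compose the
unknown with a diffeomorphism of the domain, and treat the diffeomorphism as an
additional variable with a concave quadratic penalty. This creates no false
solutions, because the energy is only being written in other coordinates. In the
linearized problem, however, the Jacobian acts as a large positive mass term and
removes the instability.\\

The results are stated and compared with earlier work in
Section~\ref{sec:results}. Section~\ref{sec:setting} contains the functional
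setting and the two propositions on which everything rests. They are proved in
Sections~\ref{sec:reduction}~--~\ref{sec:max}, which ends with the proof of the
theorem on \eqref{eq:infinite}. Section~\ref{sec:finite} treats the finite well.

\section{Multiplicity without symmetry}\label{sec:results}

We write $u_\pm=\max\{\pm u,0\}$ and $2^*=2N/(N-2)$. Our hypotheses on the
domain and the nonlinearity are:
\begin{itemize}
\item[$(\Om_1)$] $N\ge3$, and $\Om\subset\R^N$ is a bounded domain with smooth
boundary.
\item[$(f_1)$] $f(u)=u_+^{p-1}-u_-^{q-1}+f_0(u)$ with $2<q<p<2^*$. Here
$f_0\in C^1(\R)$ satisfies $|f_0'(u)|\le C(1+|u|^{q_0-2})$ for some
$q_0\in[2,q)$.
\end{itemize}
The case $p<q$ is obtained by replacing $u$ with $-u$. Arbitrary positive
coefficients in front of the two powers can be removed by rescaling $u$ and $x$.
A constant potential can be included in $f_0$.\\

Let $U$ be the radially decreasing solution of
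\begin{equation}\label{eq:U}
-\De U=f_*(U):=(U-1)_+^{p-1}\ \text{ in }\R^N,\qquad U(x)\to0
\ \text{ as }|x|\to\infty .
\end{equation}
To obtain $U-1$, extend the positive Lane--Emden solution in a ball harmonically
and rescale it. We set
\[
Q:=\int_{\R^N}f_*(U),\qquad \gamma:=1-\frac{(N-2)(p-2)}2<1,\qquad
A_k:=\Big(\frac{Qk}{|\Om|}\Big)^{1/(q-1-\gamma)} .
\]

\begin{Thm}\label{thm:infinite}
Suppose $(\Om_1)$ and $(f_1)$ hold. Then \eqref{eq:infinite} has infinitely many
solutions. More precisely, for every sufficiently large integer $k$ there is a
solution $u_k$ such that $\{u_k>0\}$ has exactly $k$ components and $\{u_k<0\}$
is connected. The functions $u_k/A_k$ are uniformly bounded and converge to $-1$
in $L^1(\Om)$, and the energy of $u_k$ tends to $+\infty$.
\end{Thm}

For the finite well we require:
\begin{itemize}
\item[$(V_1)$] $a\in L^\infty_{\rm loc}(\R^N)$, $a=0$ in $\Om$, $a>0$ a.~e.\
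outside $\Om$, and $a$ is bounded away from $0$ outside some ball.
\end{itemize}

\begin{Thm}\label{thm:finite}
Suppose $(\Om_1)$, $(f_1)$, $(V_1)$ hold and $f(0)=0$. For every sufficiently
large $k$ there is $\La_k$ such that \eqref{eq:finite} has a solution
$u_{k,\la}$ for each $\la\ge\La_k$. Every sequence $\la_n\to\infty$ has a
subsequence along which $u_{k,\la_n}$ converges in $H^1(\R^N)$ to a solution
$u_k$ as in Theorem~\ref{thm:infinite}. In particular, the number of solutions
of \eqref{eq:finite} tends to infinity as $\la\to\infty$.
\end{Thm}

\begin{Rem}
{\rm a)} In Theorem~\ref{thm:finite} the limit solutions need not be isolated.

{\rm b)} We do not settle the question for all superlinear $f$. The proof does
not cover $N=2$, equal exponents with different coefficients, or nonlinearities
depending on $x$.
\end{Rem}

For general superlinear $f$ on a general domain, the classical results give
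three nontrivial solutions \cite{Wa}, one of which changes sign \cite{CCN}.
Infinitely many solutions are known when the problem reduces to an ordinary
differential equation, as in a ball; see \cite{St2,CK}. The theory of
perturbation from symmetry \cite{BB,St1,Ra,BL} yields infinitely many solutions
on general domains if $f$ is odd up to terms of lower order, for a restricted
range of exponents. Bahri \cite{Ba} obtained them for an odd power with a
generic forcing term. None of these methods applies under $(f_1)$, where the
even part of $f$ is as large as the odd part. To our knowledge
Theorem~\ref{thm:infinite} was not known on general domains for any pair
$p\ne q$.\\

There are also many results in which the number of solutions becomes large when
a parameter in the equation tends to a limit. Examples are almost critical
problems \cite{MuP}, the Lazer--McKenna conjecture \cite{DY}, and jumping
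nonlinearities \cite{MP}. The solutions of Molle and Passaseo \cite{MP}, which
have positive peaks on a negative background, are the closest in shape to ours.
These constructions provide finitely many solutions for each fixed equation.\\

Several ingredients of our proof are borrowed. The profile \eqref{eq:U} is
familiar from the plasma problem \cite{FW}. Maximizing a reduced energy over the
positions of many spikes is the method of \cite{LNW,CPS}. The argument which
keeps the spikes apart is an adaptation of Lieb's argument for Coulomb systems;
see \cite{RS}. The use of a penalized diffeomorphism to stabilize the background
seems to be new.

\section{The functional near the singular limit}\label{sec:setting}

\paragraph{Scales.} Let $k$ be large and put
\[
A=A_k,\quad \ell=A^{-(p-2)/2},\quad \eps=A^{-(p-q)/2},\quad
m=\eps/\ell,\quad \Om_\eps=\Om/\ell .
\]
Then $kQ=\eps^2|\Om_\eps|$. The substitution $u(x)=A(v(x/\ell)-1)$ transforms
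\eqref{eq:infinite} into
\begin{equation}\label{eq:v}
-\De v=f_*(v)-\eps^2b(v)\ \text{ in }\Om_\eps,\qquad
v=1\ \text{ on }\pa\Om_\eps,
\end{equation}
where $b(v)=b_0(v)-A^{1-q}f_0(A(v-1))$ and $b_0(v)=(1-v)_+^{q-1}$. With
$F_*(v)=(v-1)_+^p/p$ and $H'=b$, the associated functional is
\[
J(v)=\int_{\Om_\eps}\Big(\frac12|\nabla v|^2-F_*(v)+\eps^2H(v)\Big).
\]
We also set
\[
d=\eps^{-2/N},\qquad \de=\eps d,\qquad \rho=c_0d .
\]
Thus $d$ is the mean distance between spikes, and $\de^2=d^{2-N}$ is the size of
the interaction of two neighbors. The small constant $c_0>0$ depends only on $N$
and $Q$ and is specified in Section~\ref{sec:max}. Finally $h=\eps^\sigma$, with
$\sigma>0$ fixed so small that
\begin{equation}\label{eq:h}
\de+d^{-1}+m^{-1}+A^{q_0-q}\le h^{100}\quad\text{for large }k .
\end{equation}
This is possible because the four terms are positive powers of $\eps$. In
particular $b-b_0=O(h^{100})$ in $C^1$ on bounded sets. Constants in $\lesssim$
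and $O(\cdot)$ do not depend on $k$ or on the parameters $(y,s)$ introduced
below, and $o(1)$ refers to $k\to\infty$. We fix a smooth cutoff function $\chi$
with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

\paragraph{The spike.} For $\mu<1$ the function
$U_\mu(x)=\mu+(1-\mu)U((1-\mu)^{(p-2)/2}x)$ solves $-\De U_\mu=f_*(U_\mu)$,
tends to $\mu$ at infinity, and satisfies
\begin{equation}\label{eq:charge}
\int_{\R^N}f_*(U_\mu)=Q(1-\mu)^\gamma .
\end{equation}
Fix $R$ such that $U\le1/2$ outside $B_R$. Let $Z=\nabla\eta$, where
$\eta\in C_c^\infty(B_R)$ is radial and nonnegative with $\eta(0)>0$. The matrix
$\int Z\otimes\nabla U$ is then a positive multiple of the identity.

\begin{Lem}\label{lem:nondeg}
If $(\vp,\ka)\in D^{1,2}(\R^N)\times\R^N$ satisfies
$-\De\vp-f_*'(U)\vp+\ka\cdot Z=0$ and $\int\vp Z=0$, then $(\vp,\ka)=0$.
\end{Lem}

\begin{proof}
Testing with $\pa_iU$ gives $\ka=0$. Expand $\vp$ in spherical harmonics. The
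regular radial solutions are multiples of $\pa_\mu U_\mu|_{\mu=0}$, which tends
to $1$ at infinity, so the radial part vanishes. In degree one the regular
solutions are multiples of $U'$. Since $U'<0$, the operator in degree one is
nonnegative, and hence those of higher degree have no kernel. Thus $\vp$ is a
combination of the $\pa_iU$, and $\int\vp Z=0$ gives $\vp=0$.
\end{proof}

\paragraph{The boundary layer.} Let $L>0$ and the decreasing function
$W:[0,L]\to[0,1]$ be determined by
\[
W''=b_0(W),\qquad W(0)=1,\qquad W(L)=W'(L)=0 .
\]
Then $W(L-\tau)=\tau^2/2+O(\tau^4)$. We put
\[
t(x)=\eps\dist(x,\pa\Om_\eps),\qquad v_0=W(\min\{t,L\}).
\]
On $\{t\le2L\}$ the function $t$ is smooth, with $|\nabla t|=\eps$ and
$|\De t|\lesssim\eps^2/m$. This set has volume $O(|\Om_\eps|/m)$. Let $D$ be the
union of the cubes of the grid $\rho\Z^N$ which are contained in $\{t>L+h\}$.
It contains $\{t>L+2h\}$. Define
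\[
\cL=-\De+\eps^2b_0'(v_0)+\eps^2h^{-2}\one_D,\qquad
\theta=\eps^2\big(1+h^{-2}\one_{\{t>L-2h\}}\big),
\]
and $\|\vp\|^2=\int(|\nabla\vp|^2+\theta\vp^2)$.

\begin{Lem}\label{lem:L}
We have $\langle\cL\vp,\vp\rangle\gtrsim\|\vp\|^2$ on $H^1_0(\Om_\eps)$.
Moreover, for $\vp\in H^1(\Om_\eps)$,
\[
\|\vp\|_\infty\lesssim\|\theta^{-1}\cL\vp\|_\infty+\sup_{\pa\Om_\eps}|\vp| .
\]
\end{Lem}

\begin{proof}
The function $-W'$ solves $-\phi''+b_0'(W)\phi=0$ and is positive on $[0,L)$.
Testing against the first Dirichlet eigenfunction on $(0,L)$ shows that the
first eigenvalue is positive. So there is $\phi>0$ on $[0,L]$ with
$-\phi''+b_0'(W)\phi=1$.

Choose $\zeta\in C^2[-2,\infty)$, constant on $[3,\infty)$, with
$\zeta'(-2)=-1$ and $\zeta''=-1$ on $[-2,2]$. After adding a constant we have
$\zeta\ge1$ and $\zeta-\zeta''\ge1$. Let $\Gamma=\zeta((t-L)/h)$ where
$t\ge L-2h$, and extend $\Gamma$ continuously by a multiple of $\phi(t)$. The
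kink at $t=L-2h$ is concave. Hence $1\lesssim\Gamma\lesssim1$ and
$\cL\Gamma\gtrsim\theta$ in the sense of distributions. Both claims follow from
the existence of this positive supersolution.
\end{proof}

\paragraph{The diffeomorphisms.} Our parameters are the positions of the spikes
and the level of the background. They range over the compact set
\[
\cY=\big\{(y,s)\in\Om_\eps^k\times[-h^2,h^2]:\ t(y_j)\ge L-h,\
|y_i-y_j|\ge8\rho\text{ for }i\ne j\big\},
\]
which is nonempty if $c_0$ is small. We write $K_j=B_R(y_j)$,
$U_j=U(\cdot-y_j)$ and $Z_j=Z(\cdot-y_j)$.

Let $\cG$ be the space of functions which are constant on each cube of $D$ and
vanish outside $D$. A bar denotes the mean value over $D$. The Bogovski\u{\i}
operator \cite[Section~III.3]{Ga} assigns linearly to $g\in\cG$ a vector field
$\xi_0$, vanishing outside $\{t>L+h\}$, such that
\[
\dv\xi_0=g-\bar g\one_D,\qquad
\|\nabla\xi_0\|_r\le C_r\|g\|_r\quad(1<r<\infty).
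\]
The constants $C_r$ do not depend on $k$. Indeed they are invariant under
dilations, and the domains $\ell\{t>L+h\}$ converge smoothly to $\Om$.

Let $\xi_1$ be the mollification of $\xi_0$ with a kernel of radius $\rho$. We
make it constant near each spike:
\[
\xi=\xi_1+\sum_j\xi^{(y_j)},\qquad
\xi^{(z)}(x)=\chi(|x-z|/\rho)\,(\xi_1(z)-\xi_1(x)).
\]
Put $M=\nabla\xi$ and $X=\xi-\xi_0$. These fields are linear in $g$ and
supported in $\{t>L+3h/4\}$. We have $M=0$ on each $B_\rho(y_j)$, and
\[
g+\dv X=\tr M+\bar g\one_D .
\]
Let $g^\sharp(x)$ be the mean of $|\nabla\xi_0|$ over $B_{8\rho}(x)$. Then
$|M|+\rho|\nabla M|\lesssim g^\sharp(x)$ on $B_{2\rho}(x)$, and
\begin{equation}\label{eq:M}
\begin{aligned}
\|M\|_2+\rho^{-1}\|X\|_2&\lesssim\|g\|_2,\\
\|M\|_\infty+\rho\|\nabla M\|_\infty+\rho^{-1}\|X\|_\infty
 &\lesssim h^{-1}\|g\|_\infty,\\
\|g^\sharp\|_1+\rho^{-1}\|X\|_1&\lesssim h^{-1}\|g\|_1 .
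\end{aligned}
\end{equation}
The bounds on $X$ use the inequalities of Poincar\'e and Morrey. For the last
two lines fix $r>N$ with $|\Om_\eps|^{1/r}\le h^{-1}$, and apply the
Bogovski\u{\i} estimate with the exponents $r$ and $r'$. Note that
$\|g\|_{r'}\le\|g\|_1$ on $\cG$. The bounds for $M$ also hold for $\nabla\xi_1$,
$\nabla\xi^{(z)}$ and $\xi^{(z)}/\rho$.

Suppose for the moment that $\|M\|_\infty<1$, so that $\Phi=\id+\xi$ is a
diffeomorphism of $\Om_\eps$, and that $v\le1$ wherever $M\ne0$. Since
$\int(\det\nabla\Phi-1)=0$, a change of variables gives
\begin{equation}\label{eq:pullback}
J(v\circ\Phi^{-1})=J(v)+\eps^2b(s)\int(\tr M)(v-s)+\int\Theta^0(M,\nabla v,v),
\end{equation}
where
\[
\begin{aligned}
\Theta^0(M,P,v)={}&\tfrac12\big(\det(I+M)\,|(I+M)^{-T}P|^2-|P|^2\big)\\
&+\eps^2\big[(\det(I+M)-1)(H(v)-H(s))-b(s)(\tr M)(v-s)\big].
\end{aligned}
\]

\paragraph{The modified functional.} We truncate all nonlinear terms. First let
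\[
\Theta=\Theta^0\cdot\chi\big(|M|/\de^{1.5}\big)\,
\chi\big(|P|/(\eps\de^{0.9})\big)\,\chi\big(|v-s|/\de\big).
\]
As a function of the three rescaled variables appearing in the cutoffs, $\Theta$
has $C^2$ norm $O(\eps^2\de^{3.3})$. Consequently
\begin{equation}\label{eq:Theta}
\begin{gathered}
|\Theta|\lesssim\eps^2\de^{3.3},\quad |\Theta_M|\lesssim\eps^2\de^{1.8},\quad
|\Theta_P|\lesssim\eps\de^{2.4},\quad
|\Theta_v|+|\Theta_s|\lesssim\eps^2\de^{2.3},\\
\text{and the Hessian of $\Theta$ with respect to $(\eps M,P,\eps v)$ is }
O(\de^{0.3}).
\end{gathered}
\end{equation}

To truncate a $C^1$ function to an interval will mean to continue it affinely,
as a $C^1$ function, outside that interval. Let $\hat f(x,\cdot)$ be $f_*$
truncated to $[U(x)-h,U(x)+h]$. It vanishes for $|x|\ge R$. Let
$\hat b(x,\cdot)$ be $b$ truncated to $[v_0(x)-h,v_0(x)+h]$ if $t(x)\le L-2h$,
and to $[-1,U(0)+1]$ otherwise. Let $\hat F$ and $\hat H$ be the primitives which
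agree with $F_*$ and $H$ on these intervals. Uniformly in $(x,v)$ we have
\begin{equation}\label{eq:trunc}
\pa_v\hat f-f_*'(U)=o(1)\one_{B_R},\qquad
\eps^2\big(\pa_v\hat b-b_0'(v_0)\big)=o(1)\theta,\qquad |\pa_v\hat b|\lesssim1 .
\end{equation}

Put $S(v,\ka)=\int_{B_R}(\ka\cdot Z\,v-\hat F(x,v))$. For $(y,s)\in\cY$ we
define on $(1+H^1_0(\Om_\eps))\times\cG\times(\R^N)^k$ the functional
\[
\begin{aligned}
I_{y,s}(v,g,\ka)={}&\int\Big(\frac12|\nabla v|^2+\eps^2\hat H(x,v)\Big)
 +\sum_{j=1}^kS\big(v(y_j+\cdot),\ka_j\big)\\
&+\eps^2b(s)\int(g+\dv X)(v-s)-\frac{\eps^2h^2}2\int g^2
 +\int\Theta(M,\nabla v,v).
\end{aligned}
\]
Tangent vectors are measured by
$\|(\vp,g,\ka)\|^2=\|\vp\|^2+\eps^2h^2\|g\|_2^2+|\ka|^2$, and derivatives by the
dual norm. The following two propositions hold for $k$ large.

\begin{Prop}\label{prop:reduction}
$I_{y,s}$ has a unique critical point, and it depends continuously on
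$(y,s)\in\cY$. The critical value $\cF(y,s)$ satisfies
\begin{equation}\label{eq:residual}
|I_{y,s}(v,g,\ka)-\cF(y,s)|\lesssim\|DI_{y,s}(v,g,\ka)\|^2
\quad\text{for all }(v,g,\ka).
\end{equation}
\end{Prop}

\begin{Prop}\label{prop:max}
Every maximum point $(y,s)$ of $\cF$ lies in the interior of $\cY$. The
corresponding critical point satisfies
$\|M\|_\infty+\|\nabla\xi_1\|_\infty=o(\de^{1.5})$, and
\[
|v-s|\lesssim\de^2,\quad|\nabla v|\lesssim\eps\de\qquad\text{on }
\{t>L+3h/4\}\setminus\bigcup_jB_{\rho/2}(y_j).
\]
\end{Prop}

\section{Reduction to finitely many variables}\label{sec:reduction}

\begin{altproof}{Proposition~\ref{prop:reduction}}
Consider the quadratic form
\[
\begin{aligned}
\cQ={}&\int\big(|\nabla\vp|^2+\eps^2b_0'(v_0)\vp^2\big)
+\sum_j\int\big(2\ka_j\cdot Z_j\vp-f_*'(U_j)\vp^2\big)\\
&+2\eps^2\int g\vp-\eps^2h^2\int g^2 .
\end{aligned}
\]
We show that the associated operator has a uniformly bounded inverse. Let $\Pi$
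be the $L^2$ projection onto $\cG$ and put $\tilde g=g-h^{-2}\Pi\vp$. The map
$(\vp,g)\mapsto(\vp,\tilde g)$ and its inverse are uniformly bounded. By
Poincar\'e's inequality on the cubes, the last two terms of $\cQ$ equal
\[
\eps^2h^{-2}\int_D\vp^2-\eps^2h^2\int\tilde g^2+O(\de^2h^{-2})\|\vp\|^2 .
\]
Write $\vp=\vp_0+\sum_j\vp_j$, where $\vp_j\in H^1_0(B_\rho(y_j))$ and $\vp_0$
is harmonic in these balls. The splitting is orthogonal for the Dirichlet
integral, and $\theta\rho^2=o(1)$. The mean value property gives
\[
\sup_{K_j}\vp_0^2\lesssim\rho^{-N}\int_{B_\rho(y_j)}\vp_0^2
\lesssim h^2\int_{B_\rho(y_j)}\theta\vp_0^2 .
\]
Together with Sobolev's inequality for $\vp_j$ this yields
\begin{equation}\label{eq:cores}
\sum_j\int_{K_j}\vp^2\lesssim\|\vp\|^2 .
\end{equation}
It also shows that, up to a form of norm $o(1)$,
\[
\cQ=\langle\cL\vp_0,\vp_0\rangle-\eps^2h^2\int\tilde g^2
+\sum_j\int\big(|\nabla\vp_j|^2-f_*'(U_j)\vp_j^2+2\ka_j\cdot Z_j\vp_j\big).
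\]
This form is block diagonal. The first block is coercive by Lemma~\ref{lem:L}.
Each block in the sum is, after a translation, the restriction to
$H^1_0(B_\rho)\times\R^N$ of one fixed form on $D^{1,2}\times\R^N$. The operator
of that form is a compact perturbation of the identity, and it is invertible by
Lemma~\ref{lem:nondeg}. Hence the restrictions are uniformly invertible as
$\rho\to\infty$.

The difference between $DI_{y,s}$ and the operator of $\cQ$ has global Lipschitz
constant $o(1)$. For the terms with $\hat F$ and $\hat H$ this follows from
\eqref{eq:trunc} and \eqref{eq:cores}. Replacing $b(s)$ with $1$ costs $O(h^2)$.
By \eqref{eq:M} and \eqref{eq:Theta}, the term with $X$ contributes $O(\de/h)$
and the term with $\Theta$ contributes $O(\de^{0.3}h^{-2})$. By the contraction
principle $DI_{y,s}$ is therefore a uniformly bi-Lipschitz bijection. All
assertions follow.
\end{altproof}

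From now on $(v,g,\ka)$ denotes the critical point of $I_{y,s}$. The function
\[
n_j=\hat f(\cdot-y_j,v)-\ka_j\cdot Z_j
\]
is supported in $\overline K_j$. We think of it as the charge of the $j$-th
spike and put $Q_j=\int n_j$. The equation for $v$ is
\begin{equation}\label{eq:EL}
-\De v=\sum_jn_j-\eps^2\hat b(x,v)-\eps^2b(s)g-\Theta_v
+\dv\big(\Theta_P-\eps^2b(s)X\big).
\end{equation}
The lower order terms grow at most linearly and the vector field is bounded, so
$v$ is bounded.

We split $v$ into three parts. Let
$\psi=(\eps^2-\De)^{-1}\dv(\Theta_P-\eps^2b(s)X)$ on $\R^N$. The gradient of the
kernel of $(\eps^2-\De)^{-1}$ has $L^1$ norm $C/\eps$. Hence
\begin{equation}\label{eq:psi}
\|\psi\|_\infty\lesssim\de^{2.4}+\de h^{-1}\|g\|_\infty .
\end{equation}
Let $G_j$ be the average over $r\in[\rho,2\rho]$ of the Dirichlet Green
potentials of $n_j$ in $B_r(y_j)$, extended by zero. Then
$-\De G_j=n_j-\sigma_j$, where $\sigma_j$ is supported in
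$\overline{B_{2\rho}(y_j)}$ and $\int\sigma_j=Q_j$. Writing $\cN$ for the
Newtonian potential, we have $G_j=\cN n_j-\cN\sigma_j$ and
\[
\eps^{-2}\|\sigma_j\|_\infty+\de^{-2}\|\cN\sigma_j\|_\infty
+\eps^{-1}\|\nabla\cN\sigma_j\|_\infty+\rho^{-2}\|G_j\|_1\lesssim\|n_j\|_\infty .
\]
The remaining part $w=v-\psi-\sum_jG_j$ solves
\begin{equation}\label{eq:w}
-\De w=\sum_j\sigma_j-\eps^2\hat b(x,v)-\eps^2b(s)g-\Theta_v+\eps^2\psi .
\end{equation}
We measure its deviation from the level $s$ by
\[
\al=\sup_{\{t\ge L+h/2\}}|w-s|,\qquad\text{and we put}\qquad e=h^2(\al+\de^2).
\]

\begin{Lem}\label{lem:rough}
The following holds for all $(y,s)\in\cY$.
\begin{itemize}
\item[\rm a)] $\|w-v_0\|_\infty+\|n_j-f_*(U_j)\|_\infty\lesssim h^2$ and
$\|g\|_\infty\lesssim1$. Moreover $|\De w|\lesssim\eps^2$, and
$|\nabla w|\lesssim\eps$ on $\{t>L/4\}$. In particular $\al\lesssim h^2$ and
$e\lesssim h^4$.
\item[\rm b)] $g=b(s)h^{-2}(w-s)+O(h^{10})$ on $D$, and
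$h^2\bar g=b(s)(\bar v-s)$.
\item[\rm c)] $\|g\|_\infty\lesssim h^{-3}(\al+\de^{1.8})$ and
$\|\psi\|_\infty\lesssim h^{10}(\al+\de^2)$.
\item[\rm d)] $G_j\ge0$ and $\sigma_j\ge0$. There is $\mu_j=w(y_j)+O(\de^2)$
such that
$\|n_j-f_*(U_{\mu_j}(\cdot-y_j))\|_\infty\lesssim\eps+\|\psi\|_\infty$.
\item[\rm e)] $v$ takes its values in the truncation intervals of $\hat f$ and
$\hat b$, at distance at least $h/2$ from their ends. Moreover $v<1$ on
$\Om_\eps\setminus\bigcup_jK_j$.
\item[\rm f)] We have $|\bar g|\lesssim h^2$, and more precisely
\[
b(s)\bar g=\frac1k\sum_j(1-w(y_j))^\gamma-\frac1{|D|}\int_D(1-w)^{q-1}+O(h^{10}).
\]
\end{itemize}
\end{Lem}

\begin{proof}
Let $T=1+h^{-2}\|w-v_0\|_\infty+\|g\|_\infty+\max_j\|n_j\|_\infty$. By
\eqref{eq:psi} and \eqref{eq:w} we have $\|\psi\|_\infty\lesssim h^{50}T$ and
$|\De w|\lesssim\eps^2T$. Hence $|\nabla w|\lesssim\eps T$ on $\{t>L/4\}$.

\emph{The equation for $g$.} For $g'\in\cG$, with associated fields $M'$ and
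$X'$,
\[
h^2\int gg'=b(s)\int(g'+\dv X')(v-s)+\eps^{-2}\int\Theta_M:M' .
\]
The choice $g'=\one_D$ gives $h^2\bar g=b(s)(\bar v-s)$. In general we insert
$v=w+\psi+\sum G_j$. By \eqref{eq:M}, the terms containing $\psi$, $G_j$ and
$\Theta_M$ are
\[
O\big(h^{-1}(\|\psi\|_\infty+\de^2T+\de^{1.8})\big)\|g'\|_1 .
\]
The integral $\int(g'+\dv X')(w-s)$ is $O(h^{-1}\al)\|g'\|_1$. After an
integration by parts it also equals $\int g'(w-s)+O(h^{-1}\de T)\|g'\|_1$.
Therefore
\begin{equation}\label{eq:g}
\begin{gathered}
g=b(s)h^{-2}(w-s)+O(h^{10}T)\ \text{ on }D,\\
\|g\|_\infty\lesssim h^{-3}\big(\al+\|\psi\|_\infty+\de^2T+\de^{1.8}\big).
\end{gathered}
\end{equation}

\emph{The equation for one spike.} For $\beta\in L^\infty(B_R)$ consider the
system
\[
n=\hat f(x,\cN n+\beta)-\ka\cdot Z,\qquad\int(\cN n+\beta)Z=0,
\]
for $(n,\ka)\in L^\infty(B_R)\times\R^N$. Its linearization at $n=f_*(U)$,
$\beta=0$ is invertible, by Lemma~\ref{lem:nondeg} and the Fredholm alternative.
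By \eqref{eq:trunc} the system therefore has a unique solution, which is a
uniformly Lipschitz function of $\beta$. If $\beta$ is a constant $\mu=O(h^2)$,
the solution is $(f_*(U_\mu),0)$. After a translation, $(n_j,\ka_j)$ solves the
system with $\beta=w+\psi-\cN\sigma_j$. Since $v_0=O(h^2)$ on $K_j$, we get
\begin{equation}\label{eq:n}
\|n_j-f_*(U_j)\|_\infty\lesssim h^2T .
\end{equation}

\emph{The equation for $w$.} On $\{t>L-2h\}$, the relations \eqref{eq:w},
\eqref{eq:g} and \eqref{eq:n} give $|\cL(w-v_0)|\lesssim\eps^2(1+h^2T)$. On
$\{t\le L-2h\}$ we have $v=w+\psi$ and $\De v_0=\eps^2(b_0(v_0)+O(1/m))$. There
\eqref{eq:trunc} gives $|\cL(w-v_0)|=o(1)\eps^2h^2T$. On the boundary
$w-v_0=-\psi$. Lemma~\ref{lem:L} now implies
\[
\|w-v_0\|_\infty\lesssim h^2(1+o(1)T).
\]
With \eqref{eq:g} and \eqref{eq:n} this yields $T\lesssim1+o(1)T$. So
$T\lesssim1$, which proves a) and b). Part c) follows from \eqref{eq:g} and
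\eqref{eq:psi}.

For d), note that $n_j\ge f_*(U_j)-Ch^2\one_{K_j}$. The Green potential of this
radial function in $B_r(y_j)$ is positive, so $G_j\ge0$ and $\sigma_j\ge0$. The
last claim in d) holds with $\mu_j=(w-\cN\sigma_j)(y_j)$, because
$\beta=\mu_j+O(\eps+\|\psi\|_\infty)$ on $K_j$.

By a) we have $v=U_j+O(h^2)$ on $K_j$, and $v=v_0+\sum G_j+O(h^2)$ everywhere.
This gives e), except for the inequality $v<1$ on $\{t<L/4\}$. There, boundary
estimates at the scale $1/\eps$ give $|\nabla(v-v_0)|\lesssim\eps h^2$, and
$W'<0$ on $[0,L/4]$.

Finally, test \eqref{eq:w} with $1-\chi(4t/L)$ and divide by
$\eps^2|\Om_\eps|=kQ$. The set $\{t\le2L\}$ contributes $O(1/m)$ to all terms
other than $\sum_jQ_j$. The mean of $\sum G_j$ is $O(\de^2)$. Now f) follows
from d) and \eqref{eq:charge}.
\end{proof}

\section{Moving one spike}\label{sec:move}

The value $\cF$ is a sum of contributions from $k$ spikes, and we do not know it
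up to the size of a single interaction. We can, however, compute its change when
one spike is moved. Let
\[
P_j=\chi\big(4\eps|x-y_j|/L\big)\,\cN n_j,\qquad w_j=w+G_j-P_j .
\]
Then $-\De P_j=n_j+\pi_j$, where $|\pi_j|\lesssim\eps^N$ and $\pi_j$ is supported
in $B_{L/\eps}(y_j)$. Thus $w_j$ is the potential $w$ with the $j$-th charge
removed. We have $|w_j-w|\lesssim\de^2$ and $|\De w_j|\lesssim\eps^2$, and
$|\nabla w_j|\lesssim\eps$ on $\{t>L/4\}$.

\begin{Lem}\label{lem:move}
Let $(y,s),(y',s)\in\cY$, where $y'$ arises from $y$ by replacing $y_j$ with a
point $z$. Put $\vartheta=w_j(z)-w_j(y_j)$. Then $|\vartheta|\lesssim h^2$ and
\[
\cF(y',s)-\cF(y,s)=-Q_j\vartheta+O(\vartheta^2+e).
\]
\end{Lem}

\begin{proof}
The bound on $\vartheta$ follows from Lemma~\ref{lem:rough}~a). We shall apply
\eqref{eq:residual} to $I_{y',s}$ at $(v',g,\ka)$, where
\[
v'=v+\vp,\qquad\vp=P_j(\cdot+y_j-z)-P_j .
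\]

\emph{Step 1: preliminary bounds.} Let
$\nu=\eps^2\int_{|x|<L/\eps}(1+|x|)^{4-2N}\,dx$. For $N=3$ we have
$\nu\lesssim\de^3$, and for $N\ge4$ we have
$\nu\lesssim\de^2d^{-2}|\log\eps|$. Hence
$\eps^2+\eps^{N-2}\lesssim\nu\lesssim h^{50}\de^2$. Since the spikes are
$8\rho$-separated,
\begin{equation}\label{eq:phi}
\eps^2\int\vp^2+\sum_{i\ne j}\sup_{K_i}\vp^2\lesssim\nu,\qquad
\eps^2\|\vp\|_1+\eps\|\nabla\vp\|_1\lesssim1 .
\end{equation}

When $y$ is replaced with $y'$, the field $\xi$ changes by
$\xi^{(z)}-\xi^{(y_j)}$. The two terms are supported in the balls $B_{2\rho}(z)$
and $B_{2\rho}(y_j)$, whose volume is $O(\eps^{-2})$. Outside these balls
$\int|\nabla\vp|^2\lesssim\de^2$. Let $B$ be one of the two balls. If $B$ is not
contained in $\{t>L+h/2\}$, the corresponding term vanishes for every $g$.
Otherwise the oscillation of $w$ on $B$ is $O(\min\{\al,\de\})$. In that case
there is a constant $c_B$ with
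\begin{equation}\label{eq:osc}
\eps^2\int_B\big(|v-c_B|^2+|v'-c_B|^2\big)\lesssim
\nu':=\al\de+\|\psi\|_\infty^2+\nu .
\end{equation}
By \eqref{eq:psi} and Lemma~\ref{lem:rough} we have $\nu'\lesssim\de$ and
$\nu'\lesssim h^8e$.

On $B_R(y_j)$ and on $B_R(z)$ we have $v-P_j=w_j+\psi$. Hence, for $|x|<R$,
\begin{equation}\label{eq:diff}
\begin{aligned}
v'(z+x)-v(y_j+x)&=(w_j+\psi)(z+x)-(w_j+\psi)(y_j+x)\\
&=\vartheta+O(\eps+\|\psi\|_\infty).
\end{aligned}
\end{equation}

\emph{Step 2: the energy.} Let $I^j_y(v)$ denote $I_{y,s}(v,g,\ka)$ without the
Dirichlet integral and without the $j$-th term $S$. Using the equation for $v$
we find $I_{y',s}(v',g,\ka)-\cF(y,s)=E_1+E_2+E_3$, where
\[
\begin{aligned}
E_1&=\int n_j\vp+\frac12\int|\nabla\vp|^2,\\
E_2&=S\big(v'(z+\cdot),\ka_j\big)-S\big(v(y_j+\cdot),\ka_j\big),\\
E_3&=I^j_{y'}(v')-I^j_y(v)-DI^j_y(v)\vp .
\end{aligned}
\]
The functions $P_j$ and $P_j+\vp$ have the same Dirichlet integral. So
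$E_1=-\int\pi_j\vp=O(\nu)$.

To compute $E_2$ we expand $S$, whose derivative is $-n_j$, and use
\eqref{eq:diff}. By Lemma~\ref{lem:rough}~d), $n_j$ differs from a radial
function by $O(\eps+\|\psi\|_\infty)$. The means of $w_j$ over spheres of radius
at most $R$ differ from its value at the center by $O(\eps^2)$. Therefore
\[
E_2=-Q_j\vartheta+O(\vartheta^2+\eps^2+\|\psi\|_\infty).
\]

In $E_3$, the term with $\hat H$ and the other spikes contribute $O(\nu)$ by
\eqref{eq:phi}. The term with $\Theta$ contributes $O(\de^{2.3})$, by
\eqref{eq:phi} and the first line of \eqref{eq:Theta}. The term with $X$ is
affine in $v$, so only its dependence on $y$ matters. By \eqref{eq:M},
\eqref{eq:osc} and Lemma~\ref{lem:rough}~c) it contributes
\[
\eps^2b(s)\int\dv\big(\xi^{(z)}-\xi^{(y_j)}\big)\,v'
=O\big(h^{-1}\|g\|_\infty\de^{1/2}\big)=O(e).
\]
Altogether $E_1+E_2+E_3=-Q_j\vartheta+O(\vartheta^2+e)$.

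\emph{Step 3: the derivative.} We subtract $DI_{y,s}(v,g,\ka)=0$ from
$DI_{y',s}(v',g,\ka)$ and estimate the squared dual norm of each contribution.
\begin{itemize}
\item $-\De\vp$ moves the charge $n_j$ from $y_j$ to $z$, up to $\pi_j$ and its
translate. These two errors give $O(\eps^{N-2})$.
\item By \eqref{eq:diff} and \eqref{eq:cores}, the error in the charge and in
the constraint of the moved spike gives
$O(\vartheta^2+\eps^2+\|\psi\|_\infty^2)$.
\item The change of $\hat b$, and of the charges and constraints of the other
spikes, gives $O(\nu)$ by \eqref{eq:phi}.
\item In the term containing $g+\dv X$, replacing $v$ with $v'$ gives
$O(h^{-2}\nu)$. Replacing $y$ with $y'$ gives $O(h^{-2}\nu')$ in the
$g$-component, by \eqref{eq:osc}, and $O(\de^2h^{-2}\|g\|_\infty^2)$ in the
$v$-component.
\item The term with $\Theta$ gives $O(h^{-2}\de^{3.6})$ inside the two balls, by
the first line of \eqref{eq:Theta}. Outside them it gives $O(h^{-2}\de^{2.6})$,
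by the second line.
\end{itemize}
Each of these quantities is $O(\vartheta^2+e)$. The lemma follows from
\eqref{eq:residual}.
\end{proof}

\section{Maximum points of the reduced functional}\label{sec:max}

\begin{altproof}{Proposition~\ref{prop:max}}
Let $(y,s)$ maximize $\cF$. Since $Q_j=Q+O(h^2)$, Lemma~\ref{lem:move} gives
\begin{equation}\label{eq:opt}
w_j(y_j)\le w_j(z)+Ce\quad\text{if }t(z)\ge L-h
\text{ and }|z-y_i|\ge8\rho\text{ for all }i\ne j .
\end{equation}
Put $\mu=\min w$ and $\tau=h^{0.9}$. By Lemma~\ref{lem:rough} we have
$\mu=O(h^2)$, and $w=\tau^2/2+O(h^2)$ on $\{t=L-\tau\}$. The same lemma shows
that on $\{t>L-\tau\}$
\begin{equation}\label{eq:Lap}
\De w=\eps^2\big(b_0(v)+b(s)g+O(h^{10})\big)-\sum_j\sigma_j,
\end{equation}
and that
\begin{equation}\label{eq:gw}
g=b(s)h^{-2}(w-\bar w)+O(h^2)\quad\text{on }D .
\end{equation}
In \eqref{eq:Lap} we have $b_0(v)\le1+Ch^2$, because $G_j\ge0$. Outside the
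balls $B_{2\rho}(y_j)$ we also have $b_0(v)\ge1-C\tau^2$.

\emph{Step 1: a lower barrier.} In the slab $\{L-\tau<t<L-h/2\}$ we have $g=0$.
There the function $w_-=\mu+\frac12(1+h)(L-h/2-t)^2$ satisfies
$\De w_-\ge\De w$. Since $h^2=o(\tau h)$, we have $w_-\le w$ on the boundary of
the slab, and hence inside. Using Lemma~\ref{lem:rough}~a) where $t\le L-\tau$,
we conclude that
\begin{equation}\label{eq:lower}
w\ge\mu+h^2/32\quad\text{on }\{t\le L-3h/4\}.
\end{equation}

\emph{Step 2: each spike almost minimizes its potential.} Suppose that
$w_j(x_0)\le\min w_j+\omega$ with $0\le\omega\lesssim h^4$. Then
$t(x_0)>L-3h/4$ by \eqref{eq:lower}. On $B=B_{20\rho}(x_0)$ we have
$w\le\mu+Ch^4$, so $g\le Ch^2$ by \eqref{eq:gw}. It follows that
\[
-\De w_j\ge\sum_{i\ne j}\sigma_i-2\eps^2\quad\text{in }B .
\]
Assume that $|y_i-x_0|\le10\rho$ for some $i\ne j$. Green's representation
formula in $B$ then gives
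\[
\omega\ge c_NQ\rho^{2-N}-C_N\eps^2\rho^2=(c_NQ-C_Nc_0^N)\,\rho^{2-N},
\]
where $c_N,C_N>0$ depend only on $N$. We choose $c_0$ so that
$C_Nc_0^N\le c_NQ/2$. Thus
\begin{equation}\label{eq:Lieb}
\omega<\tfrac12c_NQ\rho^{2-N}\quad\Longrightarrow\quad
|y_i-x_0|>10\rho\ \text{ for all }i\ne j .
\end{equation}
Taking $\omega=0$, we see that a minimum point of $w_j$ is an admissible $z$ in
\eqref{eq:opt}. Consequently
\begin{equation}\label{eq:almost}
w_j(y_j)\le\min w_j+Ce,\qquad w(y_j)\le\mu+C(\de^2+e),\qquad t(y_j)>L-3h/4 .
\end{equation}

\emph{Step 3: an upper barrier.} Let $w_+=\mu+\frac12(1-h)(L+h/2-t)_+^2$. Then
$w<w_+$ on $\{t=L-\tau\}$. Suppose that the maximum of $w-w_+$ over
$\{t\ge L-\tau\}$ is positive, and let it be attained at $x_0$.

If $x_0\notin\overline D$, then $g=0$ near $x_0$. If $x_0\in\overline D$, then
$w(x_0)\ge\bar w$, so $g\ge-Ch^2$ near $x_0$ by \eqref{eq:gw}. If $x_0$ were
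outside all the closed balls $\overline{B_{2\rho}(y_j)}$, then \eqref{eq:Lap}
would give $\De(w-w_+)\ge\eps^2h/2$ near $x_0$. This is impossible at a maximum.
So $|x_0-y_j|\le2\rho$ for some $j$.

The function $(w-w_+)(x_0)-(w-w_+)$ is nonnegative in $B_{8\rho}(x_0)$, vanishes
at $x_0$, and has Laplacian $O(\eps^2)$. By Harnack's inequality its value at
$y_j$ is $O(\de^2)$. With \eqref{eq:almost} we obtain $w\le w_+ +C(\de^2+e)$.
Hence
\begin{equation}\label{eq:flat}
0\le w-\mu\lesssim\de^2+e\quad\text{on }\{t\ge L+h/2\}.
\end{equation}

\emph{Step 4: the level $s$.} From \eqref{eq:flat} and
$h^2\bar g=b(s)(\bar v-s)$ we get
\begin{equation}\label{eq:alpha}
|\mu-s|+\al\lesssim h^2|\bar g|+\de^2+e\lesssim h^4 .
\end{equation}
Lemma~\ref{lem:rough}~f), together with \eqref{eq:almost} and \eqref{eq:flat},
now gives
\[
\bar g=(q-1-\gamma)s+O(h^4).
\]
At a fixed point $(v,g,\ka)$ the derivative $DI_{y,s}$ is Lipschitz in $s$. So
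\eqref{eq:residual} implies $\pa_s\cF=\pa_sI_{y,s}(v,g,\ka)$, that is,
\[
\begin{aligned}
\pa_s\cF&=\eps^2\Big[-b(s)\bar g|D|+b'(s)\bar g\int_D(v-s)
+b'(s)\int(\tr M)(v-\mu)\Big]+\int\Theta_s\\
&=-\eps^2|D|\Big[(1+O(h^2))\bar g+O\big(h^{-1}(\de^2+e)\big)\Big].
\end{aligned}
\]
Here we used $\int\tr M=0$ and \eqref{eq:flat}. The last bracket equals
$(q-1-\gamma)s+O(h^3)$, and $q-1-\gamma>0$. Hence the maximum is not attained at
$s=\pm h^2$.

It follows that $\pa_s\cF=0$, so $|\bar g|\lesssim h^{-1}(\de^2+e)$. Then
\eqref{eq:alpha} gives $\al\lesssim\de^2+h^2\al$. We conclude that
\begin{equation}\label{eq:final}
\al\lesssim\de^2,\qquad e\lesssim h^2\de^2=o(\rho^{2-N}).
\end{equation}

\emph{Step 5: conclusion.} By \eqref{eq:almost} and \eqref{eq:final} we may
apply \eqref{eq:Lieb} with $x_0=y_j$. Thus $|y_i-y_j|>10\rho$ for $i\ne j$, and
$(y,s)$ is an interior point of $\cY$. By \eqref{eq:M} and
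Lemma~\ref{lem:rough}~c),
\[
\|M\|_\infty+\rho\|\nabla M\|_\infty+\|\nabla\xi_1\|_\infty
\lesssim h^{-4}\de^{1.8}=o(\de^{1.5}).
\]
Let $t(x)>L+3h/4$ and $|x-y_j|\ge\rho/2$ for all $j$. In $B_{\rho/4}(x)$ we have
$|v-s|\lesssim\de^2$, and \eqref{eq:EL} gives
$\dv(\nabla v+\Theta_P)=O(\eps^2)$. So the bounded function
$\tilde v=\de^{-2}(v(x+\rho\,\cdot)-s)$ satisfies
\[
\dv\big(\nabla\tilde v+\mathbf a(\cdot,\tilde v,\nabla\tilde v)\big)=O(1)
\quad\text{in }B_{1/4}.
\]
The rescaled $C^2$ bound on $\Theta$ gives $\|\mathbf a\|_{C^1}=O(\de^{1.4})$.
Taking difference quotients, we see that the derivatives of $\tilde v$ solve
linear uniformly elliptic equations in divergence form with bounded data. The
De Giorgi--Nash estimate \cite[Theorem~8.24]{GT} bounds $\nabla\tilde v$ in a
H\"older norm on $B_{1/8}$. In particular
$|\nabla v(x)|\lesssim\de^2/\rho\lesssim\eps\de$.
\end{altproof}

\begin{altproof}{Theorem~\ref{thm:infinite}}
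Let $(y,s)$ maximize $\cF$. By Proposition~\ref{prop:max}, the map
$\Phi=\id+\xi$ is a diffeomorphism of $\Om_\eps$. It is the identity near the
boundary and a translation on each $B_\rho(y_j)$. Put $v^*=v\circ\Phi^{-1}$.

By Proposition~\ref{prop:max} and Lemma~\ref{lem:rough}~e), none of the
truncations is active. So \eqref{eq:pullback} gives
\begin{equation}\label{eq:exact}
I_{y,s}(v,g,\ka)=J(v\circ\Phi^{-1})+\sum_j\ka_j\cdot\int vZ_j
+\eps^2b(s)\bar g\int_D(v-s)-\frac{\eps^2h^2}2\int g^2 .
\end{equation}
This identity remains true under small changes of $(y,s)$ and under small
variations of $v$ in directions from $C_c^\infty(\Om_\eps)$. The function $v$ is
$C^1$ near the spikes, and $Z$ and $\xi_1$ are smooth. Hence $DI_{y,s}(v,g,\ka)$
is locally Lipschitz in $(y,s)$. By \eqref{eq:residual}, the partial derivatives
of \eqref{eq:exact} with respect to $s$ and $y_j$ coincide with those of $\cF$,
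so they vanish.

Differentiation with respect to $s$ gives
\[
\bar g\,\Big(b'(s)\int_D(v-s)-b(s)|D|\Big)=0,
\]
and therefore $\bar g=0$. Variation of $v$ now shows that
\begin{equation}\label{eq:vstar}
-\De v^*-f_*(v^*)+\eps^2b(v^*)=-\sum_i\ka_i\cdot Z(\cdot-\Phi(y_i)).
\end{equation}

Next move $y_j$ with velocity $\dot y$. On $K_j$ the map $\Phi$ changes at the
constant rate $\nabla\xi_1(y_j)\dot y$, and on the other $K_i$ it does not
change. Using \eqref{eq:vstar} to differentiate the first term of
\eqref{eq:exact}, we obtain
\[
\int(\ka_j\cdot Z_j)\,\nabla v\cdot\big(\dot y+\nabla\xi_1(y_j)\dot y\big)=0
\quad\text{for all }\dot y\in\R^N .
\]
The matrices $I+\nabla\xi_1(y_j)$ and
$\int Z_j\otimes\nabla v=\int Z\otimes\nabla U+O(h^2)$ are invertible. Thus
$\ka_j=0$, and $v^*$ solves \eqref{eq:v}. So $u_k(x)=A(v^*(x/\ell)-1)$ solves
\eqref{eq:infinite}.

We have $v<1$ outside the $K_j$. By elliptic estimates $v-U_j$ is $C^1$-small on
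$\{U_j\ge3/4\}$, and $U'<0$. Hence $\{v\ge1\}\cap\Om_\eps$ is a disjoint union
of $k$ sets which are $C^1$-close to balls. This proves the statement on the
nodal domains. By Lemma~\ref{lem:rough}, $v$ is uniformly bounded and the mean of
$|v|$ over $\Om_\eps$ is $O(h^2)$. So $u_k/A\to-1$ in $L^1(\Om)$. Finally, the
energy of $u_k$ equals
\[
\Big(\frac12-\frac1p\Big)\int_\Om(u_k)_+^p
+\Big(\frac12-\frac1q\Big)\int_\Om(u_k)_-^q+O(A^{q_0})\gtrsim A^q .
\]
\end{altproof}

\section{The finite well}\label{sec:finite}

We continue the critical point of $I_{y,s}$ to finite depth, in the spirit of
\cite[Section~6]{BP}, and then maximize again.\\

\begin{altproof}{Theorem~\ref{thm:finite}}
Fix a large $k$. Let $a_\eps(x)=\ell^2a(\ell x)$, and extend $\theta$ by
$\eps^2$ outside $\Om_\eps$. We provide
$E=\{\vp\in H^1(\R^N):\int a_\eps\vp^2<\infty\}$ with the norms
\[
\|\vp\|_\la^2=\int_{\R^N}\big(|\nabla\vp|^2+(\theta+\la a_\eps)\vp^2\big).
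\]
Suppose $\la_n\to\infty$ and $\|\vp_n\|_{\la_n}\le1$. By $(V_1)$ a subsequence
converges to an element of $H^1_0(\Om_\eps)$, weakly in $H^1(\R^N)$ and strongly
in $L^2(\R^N)$. Thus the $L^2$ norms of $\vp_n$ on $\R^N\setminus\Om_\eps$ and on
$\pa\Om_\eps$ tend to zero. If the $\vp_n$ lie in the orthogonal complement
$E^\perp$ of $H^1_0(\Om_\eps)$, then $\vp_n\to0$ in $L^2(\R^N)$.

Define a function $f_1(x,v)$ as follows, with a small $\eta_0>0$.
\begin{itemize}
\item For $x\notin\Om_\eps$ it is $f_*-\eps^2b$ truncated to $[0,2]$.
\item For $x\in\Om_\eps$ with $t(x)<L/4$ it is $f_*$ truncated to
$[0,1+\eta_0]$.
\item Elsewhere it is zero.
\end{itemize}
We choose $\eta_0$ so that $f_*'(1+\eta_0)\le h\eps^2$. Since $f(0)=0$ we have
$f_1(x,1)=0$. For $v\in1+E$ set
\[
\begin{aligned}
I^\la_{y,s}(v,g,\ka)={}&I_{y,s}(v|_{\Om_\eps},g,\ka)
-\int_{\R^N}\int_1^vf_1(x,r)\,dr\,dx\\
&+\frac12\int_{\R^N\setminus\Om_\eps}\big(|\nabla v|^2+\la a_\eps(v-1)^2\big).
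\end{aligned}
\]

Add the two exterior quadratic terms to $\cQ$. With respect to the splitting
$E=H^1_0(\Om_\eps)\oplus E^\perp$, the resulting form differs from
$\cQ\oplus\|\cdot\|_\la^2$ by a form whose norm tends to zero as $\la\to\infty$.
The term with $f_1$ adds at most $2h$ to the Lipschitz constant of the remainder
when $\la$ is large. So Proposition~\ref{prop:reduction} holds for
$I^\la_{y,s}$, uniformly for large $\la$.

Extend the critical point $(v,g,\ka)$ of $I_{y,s}$ by $v=1$. Then $f_1(x,v)=0$
by Lemma~\ref{lem:rough}~e). At this point $DI^\la_{y,s}$ is the functional
$\vp\mapsto\int_{\pa\Om_\eps}\vp\,\pa_{\mathbf n}v$, whose norm tends to zero.
Therefore the critical point $(v^\la,g^\la,\ka^\la)$ of $I^\la_{y,s}$ converges
to $(v,g,\ka)$, and its critical value $\cF^\la$ converges to $\cF$, uniformly on
$\cY$.

The convergence $v^\la\to v$ also holds in $C^1_{\rm loc}(\Om_\eps)$, by the
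regularity argument in Step~5 above. Outside a compact subset of $\Om_\eps$,
Kato's inequality gives $-\De|v^\la-1|\le C(1+|v^\la-1|)$, with $C$ independent
of $\la$. The local maximum principle on balls of small radius $r$ then yields
\[
|v^\la(x)-1|\le Cr^{-N/2}\|v^\la-1\|_{L^2(B_r(x))}+Cr^2
\]
for $x$ outside $\Om_\eps$ or near its boundary. Since $v$ is continuous and
equals $1$ outside $\Om_\eps$, it follows that $v^\la\to v$ uniformly on $\R^N$.

Now let $(y^\la,s^\la)$ maximize $\cF^\la$. As $\la\to\infty$ these points
approach the set of maximum points of $\cF$. By Proposition~\ref{prop:max} and
Lemma~\ref{lem:rough}~e), for large $\la$ they are interior points of $\cY$ and
no truncation is active. The map $\Phi$ is the identity near and outside
$\pa\Om_\eps$. Hence \eqref{eq:exact} holds for $I^\la_{y,s}$, up to an additive
constant, with $J$ replaced by the rescaled energy of \eqref{eq:finite}. As in
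the proof of Theorem~\ref{thm:infinite} we obtain $\bar g^\la=0$ and
$\ka^\la=0$. This gives a solution $u_{k,\la}$ of \eqref{eq:finite} with the
asserted convergence.

For each $k$ the possible limits form a compact set. These sets are disjoint for
different $k$, because the numbers of nodal domains differ. This proves the last
assertion.
\end{altproof}

\begin{thebibliography}{99}

\bibitem{AR} A.~Ambrosetti, P.~H.~Rabinowitz: Dual variational methods in
critical point theory and applications. J. Funct. Anal. {\bf 14} (1973).

\bibitem{Ba} A.~Bahri: Topological results on a certain class of functionals and
application. J. Funct. Anal. {\bf 41} (1981).

\bibitem{BB} A.~Bahri, H.~Berestycki: A perturbation method in critical point
theory and applications. Trans. Amer. Math. Soc. {\bf 267} (1981).

\bibitem{BL} A.~Bahri, P.-L.~Lions: Morse index of some min-max critical points.
I. Application to multiplicity results. Comm. Pure Appl. Math. {\bf 41} (1988).

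\bibitem{BPW} T.~Bartsch, A.~Pankov, Z.-Q.~Wang: Nonlinear Schr\"odinger
equations with steep potential well. Commun. Contemp. Math. {\bf 3} (2001).

\bibitem{BP} T.~Bartsch, M.~Parnet: Nonlinear Schr\"odinger equations near an
infinite well potential. arXiv preprint (2012).

\bibitem{BW} T.~Bartsch, Z.-Q.~Wang: Existence and multiplicity results for some
superlinear elliptic problems on $\R^N$. Comm. Partial Differential Equations
{\bf 20} (1995).

\bibitem{CCN} A.~Castro, J.~Cossio, J.~M.~Neuberger: A sign-changing solution
for a superlinear Dirichlet problem. Rocky Mountain J. Math. {\bf 27} (1997).

\bibitem{CK} A.~Castro, A.~Kurepa: Infinitely many radially symmetric solutions
to a superlinear Dirichlet problem in a ball. Proc. Amer. Math. Soc. {\bf 101}
(1987).

\bibitem{CPS} G.~Cerami, D.~Passaseo, S.~Solimini: Infinitely many positive
solutions to some scalar field equations with nonsymmetric coefficients. Comm.
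Pure Appl. Math. {\bf 66} (2013).

\bibitem{DY} E.~N.~Dancer, S.~Yan: On the superlinear Lazer--McKenna conjecture.
J. Differential Equations {\bf 210} (2005).

\bibitem{FW} M.~Flucher, J.~Wei: Asymptotic shape and location of small cores in
elliptic free-boundary problems. Math. Z. {\bf 228} (1998).

\bibitem{Ga} G.~P.~Galdi: An Introduction to the Mathematical Theory of the
Navier--Stokes Equations. Steady-State Problems. 2nd ed., Springer, 2011.

\bibitem{GT} D.~Gilbarg, N.~S.~Trudinger: Elliptic Partial Differential
Equations of Second Order. 2nd ed., Springer, 1983.

\bibitem{LNW} F.-H.~Lin, W.-M.~Ni, J.~Wei: On the number of interior peak
solutions for a singularly perturbed Neumann problem. Comm. Pure Appl. Math.
{\bf 60} (2007).

\bibitem{MP} R.~Molle, D.~Passaseo: Existence and multiplicity of solutions for
elliptic equations with jumping nonlinearities. J. Funct. Anal. {\bf 259}
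(2010).

\bibitem{MuP} M.~Musso, A.~Pistoia: Tower of bubbles for almost critical
problems in general domains. J. Math. Pures Appl. {\bf 93} (2010).

\bibitem{Ra} P.~H.~Rabinowitz: Multiple critical points of perturbed symmetric
functionals. Trans. Amer. Math. Soc. {\bf 272} (1982).

\bibitem{RS} S.~Rota Nodari, S.~Serfaty: Renormalized energy equidistribution
and local charge balance in 2D Coulomb systems. Int. Math. Res. Not. (2015).

\bibitem{St1} M.~Struwe: Infinitely many critical points for functionals which
are not even and applications to superlinear boundary value problems.
Manuscripta Math. {\bf 32} (1980).

\bibitem{St2} M.~Struwe: Superlinear elliptic boundary value problems with
rotational symmetry. Arch. Math. {\bf 39} (1982).

\bibitem{Wa} Z.-Q.~Wang: On a superlinear elliptic equation. Ann. Inst.
H.~Poincar\'e Anal. Non Lin\'eaire {\bf 8} (1991).

\end{thebibliography}

\end{document}
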